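# Asymptotic one-dimensional symmetry for all invading reactions: proof of a conjecture of Hamel and Rossi

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamel and Rossi proved that solutions of the Fisher–KPP equation with convex, or asymptotically convex, initial support become locally planar. They conjectured the same for every reaction with the invasion property. We prove this conjecture for all $C^1$ reactions and in all dimensions, and we identify the limits as the fronts and floors of the minimal propagating terrace. The result is local: for a support of any shape, it holds along every sequence of points that sees the nearest part of the support in a single direction.

## 1. Introduction

We consider solutions $0\le u\le1$ of
$$u_t=\Delta u+f(u),\qquad t>0,\ x\in\mathbb R^N, \tag{1}$$
where $f\in C^1([0,1])$ and $f(0)=f(1)=0$. Our only further assumption on $f$ is the *invasion property*:

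**(I)** There are $\theta\in(0,1)$ and $\rho>0$ such that $u(t,\cdot)\to1$ locally uniformly whenever $u(0,\cdot)\ge\theta$ on a ball of radius $\rho$.

Equivalently, $f>0$ just below $1$ and $\int_s^1f>0$ for all $s\in[0,1)$; see [HR3, §2.1]. This covers monostable, ignition and unbalanced bistable reactions, as well as degenerate multistable ones.

Let $\Omega(u)$ be the set of locally uniform limits of $u(t_n,x_n+\cdot)$, where $t_n\to\infty$ and $x_n\in\mathbb R^N$. For a nonempty measurable set $U$, write $d(x)=\operatorname{dist}(x,U)$ and let $\pi(x)$ be the set of points of $\overline U$ nearest to $x$. Put
$$U_\rho=\{x\in U:\operatorname{dist}(x,\partial U)\ge\rho\},\qquad 
\mathcal O(x)=\sup_{\xi\in\pi(x),\ y\in U\setminus\{\xi\}}\frac{x-\xi}{|x-\xi|}\cdot\frac{y-\xi}{|y-\xi|}.$$

The following parabolic analogue of De Giorgi's conjecture was proposed in the last section of [HR1]; see also [HR2, Question 2].

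**Conjecture (Hamel–Rossi).** *Assume (I). Let $u(0,\cdot)=\mathbf 1_U$, where $U$ is at finite Hausdorff distance from $U_\rho$ and*
$$\limsup_{d(x)\to\infty}\mathcal O(x)\le0. \tag{O}$$
*Then every element of $\Omega(u)$ is one-dimensional, and is either constant or strictly monotone.*

Condition (O) holds for every set at finite Hausdorff distance from a convex set [HR1].

### Previous results

- For bounded $U$, one-dimensional symmetry follows from Jones's reflection argument [J]. Du and Matano [DM] proved convergence to terraces under nondegeneracy assumptions on $f$.
- For $U$ at finite distance from a half-space, symmetry is known under various assumptions on $f$; see [BH, P] and the references in [HR1].
- For general convex $U$, or under (O), the best result is that of Hamel and Rossi [HR1]. They proved the conjecture when $f>0$ on $(0,1)$ and $f(s)/s$ is nonincreasing. Their proof uses the subadditivity of such $f$, and it does not identify the limit profiles.
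- For other reactions, [HR3] gives partial flattening results for subgraphs. In the bistable and ignition cases, Guo, Hamel and Rossi [GHR] showed that $\Omega(u)$ *contains* planar fronts when the invasion shape has a regular boundary point.

To our knowledge, the conjecture was open even for the cubic bistable reaction and convex $U$.

### New results

We use the following homogeneous case of [DGM, Theorem 1.10]. Under (I) there are zeros $0=a_0<\dots<a_k=1$ of $f$, called *floors*, speeds $c_1\ge\dots\ge c_k>0$, and profiles $\varphi_i$ satisfying
$$\varphi_i''+c_i\varphi_i'+f(\varphi_i)=0,\qquad \varphi_i'<0,\qquad \varphi_i(-\infty)=a_i,\quad\varphi_i(+\infty)=a_{i-1}.$$
They have two further properties.

- **(T1)** For $i\ge1$, $f>0$ just below $a_i$. In particular, $f'(a_i)\le0$.
- **(T2)** At any common value, $\varphi_i$ is at least as steep as any traveling wave with values in $[0,1]$.

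This is the *minimal terrace*. For monostable, ignition and bistable reactions, $k=1$ and $\varphi_1$ is the front of minimal speed.

We allow all initial data satisfying

**(D)** $0\le u_0\le\mathbf 1_U$, and every point of $U$ lies within a fixed distance of a ball of radius $\rho$ on which $u_0\ge\theta$.

A sequence $(x_n)$ *has direction* $e\in\mathbb S^{N-1}$ if $d(x_n)\to\infty$ and
$$y_n\in U,\quad\frac{|x_n-y_n|}{d(x_n)}\to1\qquad\Longrightarrow\qquad\frac{x_n-y_n}{|x_n-y_n|}\to e .$$

**Theorem.** *Assume (I) and (D). Let $t_n\to\infty$ and let $(x_n)$ have direction $e$. Then every locally uniform subsequential limit of $u(t_n+t,x_n+x)$ is either a floor or a planar front $\varphi_i(x\cdot e-c_it+s)$, with $s\in\mathbb R$.*

The direction hypothesis cannot be dropped, since symmetry fails for V-shaped supports [HR1].

**Corollary A.** *The Hamel–Rossi conjecture is true. More precisely, assume (I), (D) and (O). If $d$ is bounded, then $\Omega(u)=\{1\}$. Otherwise*
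$$\Omega(u)=\{a_0,\dots,a_k\}\cup\{x\mapsto\varphi_i(x\cdot e+s):1\le i\le k,\ e\in\mathcal E,\ s\in\mathbb R\},$$
*where $\mathcal E$ is the set of limits of $(x_n-\xi_n)/|x_n-\xi_n|$ with $d(x_n)\to\infty$ and $\xi_n\in\pi(x_n)$.*

For an arbitrary support, the solution is planar at most points. Call $x$ *$\varepsilon$-planar* if, for every $t\ge1$, the function $u(t,x+\cdot)$ is within $\varepsilon$, in $C^2(B_{1/\varepsilon})$, of the set of floors and planar terrace profiles.

**Corollary B.** *Assume (I) and (D). For each $\varepsilon>0$, the proportion of $\varepsilon$-planar points in $B_{d(x)/2}(x)$ tends to $1$ as $d(x)\to\infty$.*

We also obtain the full flattening property studied in [HR3], for graphs of bounded local oscillation.

**Corollary C.** *Assume (I). Let $u_0$ be the indicator of $\{x_N\le\Gamma(x')\}$, where $\Gamma$ has uniformly bounded oscillation on unit balls and $\limsup_{|x'|\to\infty}\Gamma(x')/|x'|\le0$. Then $\nabla_{x'}u\to0$ as $t\to\infty$, locally uniformly in $x'$ and uniformly in $x_N$. If $\lambda\in(0,1)$ is not a floor, the slope of the graph $\{u(t,\cdot)=\lambda\}$ tends to $0$ locally uniformly in $x'$.*

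### Method

We start from the idea used by Hamel, Lutscher and Zhang [HLZ, §4.4] for a two-patch model, where reflection is also unavailable. They add a spatially decaying exponential to the Fife–McLeod barriers [FM], so that the front is shielded from the interface. They then trap the limits between two shifts of a front and apply a Liouville theorem.

Here the initial support plays the role of the first patch. Shielding traps $u$ between two time shifts of a monotone solution $v$ (Section 3). The main new ingredient is a weighted estimate for $-\nabla v/v_t$ (Section 4). It shows that level sets move at least at their mean speed, with equality only in direction $e$. Sections 5 and 6 exclude faster motion.

Quotients of derivatives are classical in work on De Giorgi's conjecture [AC]. Blow-downs of arrival times appear in [W], and bounded-width arguments in [Z].

### Conventions

We write $\mathcal H=\partial_t-\Delta$ and $\langle z\rangle=(1+|z|^2)^{1/2}$.

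First derivatives of a solution $u$ solve $\mathcal Hz=f'(u)z$. They are uniformly bounded in $W^{2,1}_s$ on unit cylinders in $\{t\ge1\}$, for every $s<\infty$. A *limit* of a solution is a locally uniform limit of its translates along times tending to infinity. The first derivatives and the spatial Hessian then converge too. We pass to subsequences without comment.

For a Lipschitz function $T$, we denote by $\widetilde T$ its mollification at a large fixed radius. Thus $\widetilde T-T$ is bounded, $\nabla\widetilde T$ is an average of $\nabla T$, and $\|\Delta\widetilde T\|_\infty$ is as small as we wish.

## 2. One-dimensional profiles

Fix $i$ and write $a=a_{i-1}$, $b=a_i$, $c=c_i$, $\varphi=\varphi_i$.

The function $\lambda=\varphi''/|\varphi'|$ solves $\lambda'=\lambda^2-c\lambda+f'(\varphi)$ on all of $\mathbb R$. It is therefore bounded, and it converges at $+\infty$ to a root of $\lambda^2-c\lambda+f'(a)$. This root is nonnegative because $\varphi'$ is bounded. Hence
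$$|\varphi''|\le C|\varphi'|,\qquad \lim_{+\infty}\varphi''/|\varphi'|\ge0,\qquad f'(a)\le c^2/4. \tag{2}$$

For a decreasing solution of $\psi''+\gamma\psi'+f(\psi)=0$, the function $Y$ defined by $Y(\psi)=\psi'^2/2$ solves
$$Y'=\gamma\sqrt{2Y}-f. \tag{3}$$
For two solutions of (3) with the same $\gamma>0$, the quantity $|Y_1-Y_2|$ is nondecreasing. In particular, *a decreasing wave with speed $c$ and upper limit $b$ is a translate of $\varphi$.*

Let $Y_0\in C([0,1])$ be the function associated with the whole terrace. It vanishes exactly at the floors. Choose $\beta_0\in(a,b)$ with $f>0$ on $[\beta_0,b)$. For $\beta\in(\beta_0,b)$, let $\psi_{\beta,\gamma}$ be the solution with $\psi(0)=\beta$ and $\psi'(0)=0$. We say that it *descends to* a level if it reaches that level at some $\ell<\infty$, with $\psi'<0$ on $(0,\ell]$. It always descends to $\beta_0$.

**Lemma 1.**

(a) *If $0<\gamma<c$, then $\psi_{\beta,\gamma}$ descends to $0$ for all $\beta$ close to $b$.*

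(b) *If $\lambda\in(a,b)$, then for each $\beta$ close to $b$ there is $\gamma>c$ such that $\psi_{\beta,\gamma}$ descends to $\lambda$.*

(c) *Let $\gamma>c$ and $\mu>0$ satisfy $\gamma\mu-\mu^2>f'(a)^+$. There is a $C^1$, piecewise $C^2$ function $g$ on $[0,\infty)$ with $g(0)=1$, $g'<0$, $g(\infty)=a$, and*
$$g''+\gamma g'+f(g)\le0,\qquad g-a\ge C^{-1}e^{-\mu\xi},\qquad |g''|\le C|g'|,\qquad\liminf_{+\infty}g''/|g'|\ge0.$$

*Proof.* Let $Y_\beta$ correspond to $\psi_{\beta,\gamma}$.

(a) The functions $Y_\beta$ increase with $\beta$. If the claim fails, each of them vanishes at a lower endpoint $s_\beta\ge0$. They are uniformly Lipschitz. As $\beta\uparrow b$, they therefore converge to a solution $Y_*$ of (3) that is positive on an interval $(s_*,b)$ and vanishes at both ends.

Let $D=Y_*-Y_0$. At a point of $(s_*,b)$ where $D\le0$, we have $D'=\gamma\sqrt{2Y_*}-c_j\sqrt{2Y_0}<0$ for some $j\le i$. Since $D(b)=0$, there is no such point. So $Y_*>Y_0$ on $(s_*,b)$, and $s_*$ is a floor. Thus $Y_*$ defines a traveling wave strictly steeper than $\varphi$, contrary to (T2).

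(b) For $\gamma=c$, the monotonicity of $|Y_0-Y_\beta|$ gives $Y_\beta\ge Y_0-Y_0(\beta)$. Hence $\psi_{\beta,c}$ descends to $\lambda$ when $\beta$ is close to $b$. This property is open in $\gamma$.

(c) Put $g=\varphi+\varepsilon e^{-\mu\xi}$ on the half-line where this function is at most $b$. For some $s\in[\varphi,g]$,
$$g''+\gamma g'+f(g)=(\gamma-c)\varphi'-\varepsilon e^{-\mu\xi}\big(\gamma\mu-\mu^2-f'(s)\big).$$
For large $|\xi|$, uniformly in $\varepsilon\le1$, the value $s$ is close to $a$ or $b$, and both terms are negative. On the remaining compact interval, the first term dominates when $\varepsilon$ is small.

If $b<1$, continue $g$ to the left by solving $g''+\gamma g'+f(g)=0$. Since $\gamma>c_j$ for $j>i$, the difference $Y-Y_0$ stays positive and increases on $[b,1]$. So $g$ reaches $1$ with nonzero slope. Translate $g$, and use (2) for the last two properties. ∎

We extend $g$ by $1$ on $(-\infty,0]$. It remains a generalized supersolution.

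## 3. Reduction to a monotone solution

### The comparison solution

We use expanding subsolutions as in [AW]. Suppose that $\psi=\psi_{\beta,\gamma'}$ descends to $0$, and extend it by $\beta$ on the left and by $0$ on the right. If $0<\gamma<\gamma'$ and $r_0=N/(\gamma'-\gamma)$, then
$$\psi(|x-y|-r_0-\gamma t) \tag{4}$$
is a generalized subsolution of (1) for $t\ge0$, for every $y$.

Fix one such function for the top front $i=k$, with $\gamma<\gamma'<c_k$, and write $\gamma=1/L$. Let $v$ solve (1) with initial datum
$$v_0(x)=\psi(d(x)-r_0).$$
Comparison with (4), for all $y\in U$, gives $v(s,\cdot+z)\ge v_0$ whenever $L|z|\le s$. A second comparison gives $v(t+s,x+z)\ge v(t,x)$. Hence
$$|\nabla v|\le Lv_t. \tag{5}$$

The same argument applies to the solution starting from a single bump. Its monotone limit is constant by the same inequality, and equals $1$ because $f>0$ on $[\beta,1)$. So $v\to1$ uniformly on each set $\{d\le C\}$. The strong maximum principle gives $v_t>0$.

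By (5), the strong maximum principle and forward uniqueness,
$$\text{every limit $w$ of $v$ is a constant zero of $f$, or has $w_t>0$ everywhere.} \tag{6}$$
In particular, at large times $v_t$ is bounded away from zero on any compact set of levels where $f\neq0$. The local $L^1$–$L^\infty$ estimate for the positive solution $v_t$ also gives
$$v_t(t,x)\le C\sup_{B_1(x)}\big(v(t,\cdot)-v(t-1,\cdot)\big),\qquad t\ge1. \tag{7}$$

Define
$$q=v_t,\qquad p=\nabla\log q,\qquad M=-\nabla v/q,\qquad T_\lambda(x)=\inf\{t\ge0:v(t,x)\ge\lambda\}.$$
Then $|M|\le L$. The arrival time $T_\lambda$ is $L$-Lipschitz, and $\nabla T_\lambda(x)=M(T_\lambda(x),x)$ wherever $T_\lambda>0$.

**Lemma 2.** *Let $a=a_{i-1}$, $c=c_i$, $\lambda\in(a,a_i)$ and $0<\kappa\le c^2/2$. As $d(x)\to\infty$, uniformly in $t\ge0$,*
$$T_\lambda(x)=d(x)/c+o(d(x)),\qquad v(t,x)-a\le e^{\kappa(t-T_\lambda(x))+o(d(x))}. \tag{8}$$

*Proof.* Lemma 1(a) and (4) give $T_\lambda\le d/\gamma+C_\gamma$ for every $\gamma<c$.

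Now let $\gamma>\gamma'>c$, and take $g$ from Lemma 1(c) with speed $\gamma'$ and $\mu=c/2$. Fix $x$. We have $v_0=0$ on $B_R(x)$, where $R=d(x)-C$. Put
$$S(y)=(A^2+|y-x|^2)^{1/2},\qquad A=\frac{2N}{\gamma-\gamma'},\qquad \bar v=g(R-\gamma t-S).$$
Then $\bar v(0,\cdot)\ge v_0$, and where $\bar v<1$,
$$\mathcal H\bar v-f(\bar v)\ge\tfrac12(\gamma-\gamma')|g'|+(1-|\nabla S|^2)g''.$$
The right side is nonnegative if $|y-x|$ is large, or if the argument of $g$ is large. So $\bar v$ is a supersolution as long as $R-\gamma t\ge C$. Consequently, for each $\delta>0$, we have $v\le a+\delta$ on $\{d\ge\gamma t+C_\delta\}$.

By (2), we can choose $\delta$ so that $f'\le\gamma\mu-\mu^2$ on $[a,a+\delta]$. In the cone $|y-x|\le d(x)-C_\delta-\gamma t$, compare $(v-a)^+$ with a multiple of
$$e^{\gamma\mu t}\int_{\mathbb S^{N-1}}e^{\mu e'\cdot(y-x)}\,de'.$$
This function solves $\mathcal Hz=(\gamma\mu-\mu^2)z$, and the integral is at least $C^{-1}(1+|y-x|)^{-N}e^{\mu|y-x|}$. We obtain
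$$v(t,x)-a\le C_\gamma(1+d(x))^Ne^{-\frac c2(d(x)-\gamma t)}.$$
Since $\gamma>c$ is arbitrary, this gives the first assertion, and the second for $t\le T_\lambda(x)$. For larger $t$ the second is trivial. ∎

### Shielding and trapping

**Lemma 3.** *There is $\tau>0$ such that, uniformly in $x$ as $t\to\infty$,*
$$v(t-\tau,x)\le u(t,x)\le v(t+\tau,x)+o(1).$$

*Proof.* By (I) and (D), $u(\tau,\cdot)\ge v_0$ for large $\tau$. This gives the lower bound.

Extend $f$ linearly beyond $1$ as a $C^1$ function. Put $\gamma=1/L$ and $\mu=\gamma/8$. Choose $\beta_0<\beta_1<1$ with $f>0$ on $[\beta_0,1)$ and $f'\le2\mu^2$ on $[\beta_1,\infty)$. Let $\chi$ be smooth and nondecreasing, equal to $0$ below $\beta_0$ and to $1$ above $\beta_1$.

The shielding term is
$$E=Ae^{-\mu(\widetilde d(x)-\gamma t/2)},$$
where $|\Delta\widetilde d|\le\mu$ and $A$ is chosen so that $E(0,\cdot)\ge1$ on $U$. It satisfies $\mathcal HE\ge2\mu^2E$. Set
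$$\tau(t)=\tau_0+\int_0^te^{-\mu\gamma s/2}ds,\qquad V=v(t+\tau(t),x),\qquad\bar u=V+\chi(V)E.$$
For large $\tau_0$ we have $V(0,\cdot)\ge\beta_1$ on $U$, so $\bar u(0,\cdot)\ge u_0$.

Where $V\le\beta_0$ or $V\ge\beta_1$, the choices above give $\mathcal H\bar u\ge f(\bar u)$. In the remaining region, $v_t\ge q_0>0$ by (6), and $d(x)\ge\gamma(t+\tau_0)-C$ by Lemma 2. There,
$$\mathcal H\bar u-f(\bar u)\ge q_0\tau'-CE\ge\big(q_0-Ce^{-\mu\gamma\tau_0}\big)e^{-\mu\gamma t/2}.$$
The constants do not depend on large $\tau_0$, so the right side can be made positive.

Thus $u\le v(t+\tau(\infty),\cdot)+E$. Finally, $E\to0$ uniformly on $\{d\ge3\gamma t/4\}$, and $v\to1$ uniformly on the complement. ∎

The next lemma is a version of [BH, Theorem 3.1] that needs no assumption at the end states.

**Lemma 4.** *An entire solution $\hat u$ lying between two translates of $\varphi_i(x\cdot e-c_it)$ is itself such a translate.*

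*Proof.* Write $X=(t,x)$, $\xi(X)=x\cdot e-c_it$ and $P(X)=|\varphi_i'(\xi(X))|$. Suppose $\varphi_i(\xi+C_0)\le\hat u\le\varphi_i(\xi-C_0)$. By (2), $\log P$ is Lipschitz and $|\hat u-\varphi_i(\xi)|\le CP$. Interior estimates for this difference give $|\nabla\hat u|\le CP$.

Fix $Z$ with $\xi(Z)=0$. Put $Z_\sigma=Z-(0,\sigma e)$ and $D_\sigma=\hat u(\cdot+Z_\sigma)-\hat u$. Let $\sigma_*\in[0,2C_0]$ be minimal such that $D_\sigma\ge0$ for all $\sigma\ge\sigma_*$.

Suppose $\sigma_*>0$. The gradient bound and minimality give points $X_n$ with $D_{\sigma_*}(X_n)=o(P(X_n))$. By Harnack's inequality, $D_{\sigma_*}(X_n+X)=o(P(X_n))$ for every $X$ with negative time coordinate. Choose an integer $m$ with $m\sigma_*>2C_0+1$. Choose $X$ so that all the points $X+jZ_{\sigma_*}$, $0\le j\le m$, have negative time coordinate. Summing gives
$$\hat u(X_n+X+mZ_{\sigma_*})-\hat u(X_n+X)=o(P(X_n)).$$
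The trapping bounds the left side below by $P(X_n)/C$, a contradiction.

So $\sigma_*=0$ for every such $Z$. Therefore $\hat u$ is a nonincreasing function of $\xi$ alone, and the uniqueness noted after (3) applies. ∎

By Lemmas 3 and 4, **it suffices to prove the Theorem for $v$.**

From now on, denote the sequence in the Theorem by $(t_n^0,x_n^0)$. Put $R_n=d(x_n^0)$, and let $w$ be a limit of $v$ along this sequence. If $w$ takes only floor values, we are done. Otherwise it takes a value in some interval $(a_{j-1},a_j)$, and Lemma 2 gives
$$R_n/t_n^0\to c:=c_j .$$

A sequence $(t_n,x_n)$, possibly indexed by a subsequence, is called *nearby* if
$$|t_n-t_n^0|+|x_n-x_n^0|=o(R_n).$$
We use the same word for $(x_n)$ alone. A bound or a convergence that holds along every nearby sequence holds uniformly on neighborhoods of any size $o(R_n)$, as one sees by choosing worst points. Such a bound therefore passes to a global bound for $w$.

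## 4. The weighted estimate

**Proposition 5.** *There is a compact convex set $\mathcal B\subset\{|M|\le1/c\}$ with*
$$\mathcal B\cap\{|M|=1/c\}\subset\{e/c\} \tag{9}$$
*such that $\operatorname{dist}(M(t_n,x_n),\mathcal B)\to0$ along every nearby sequence with $\liminf q(t_n,x_n)>0$.*

*Proof.* Call a pair $(\nu,r)\in\mathbb R^N\times\mathbb R$ *admissible* if $|\nu|<r<2c-|\nu|$ and, for all large $n$,
$$\nu\cdot(x_n^0-y)+r|x_n^0-y|\ge cR_n\qquad\text{for all }y\in U. \tag{10}$$
With $\alpha=M/|M|^2$, define the uniformly convex quadratic polynomial
$$\Phi(M)=\big((2c-r)^2-|\nu|^2\big)|M|^2-2\nu\cdot M-1=|M|^2\big((2c-r)^2-|\alpha+\nu|^2\big).$$
Let $\mathcal B$ be the intersection of the sets $\{\Phi\le0\}$ over all admissible pairs.

*Step 1: the shape of $\mathcal B$.* The pair $(0,c)$ is admissible, so $|M|\le1/c$ on $\mathcal B$.

Let $\varepsilon\in(0,1)$. For $y\in U$, put $z=(x_n^0-y)/R_n$, so that $|z|\ge1$. By the direction hypothesis there is $\delta>0$ such that, for large $n$, $|z|\le1+\delta$ implies $e\cdot z\ge1-\varepsilon$. Choose $s\in(0,\varepsilon)$ with $(1-2s)(1+\delta)\ge1$. Treating the cases $|z|\le1+\delta$ and $|z|>1+\delta$ separately, we get
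$$s\,e\cdot z+(1-s+s\varepsilon)|z|\ge1.$$
So $(sce,\ c(1-s+s\varepsilon))$ is admissible.

If $e'/c\in\mathcal B$ with $|e'|=1$, then $|e'+se|\ge1+s-s\varepsilon$. Squaring gives $e'\cdot e\ge1-2\varepsilon$. This proves (9).

*Step 2: an identity.* Fix an admissible pair, a nearby sequence and $\eta>0$. For a large integer $m$, put
$$G(M)=(\Phi(M)-\eta)_+^m,\qquad\omega(t,y)=\nu\cdot(y-x_n)-r\langle y-x_n\rangle+c^2(t_n-t),$$
$$\Theta=G(M)e^\omega,\qquad I(t)=\int_{\mathbb R^N}q^2\Theta\,dy\qquad(t\ge1).$$
On $\{G>0\}$, write $\zeta=\nabla\log G(M)$ and $\vartheta=\nabla\log\Theta=\zeta+\nabla\omega$. The integrands below vanish outside this set.

Since $G$ vanishes near $M=0$, we have $|\alpha|\le C$ and $|\nabla\alpha|\le C|\nabla M|$ on $\{G>0\}$. The functions $q$, $qp$ and $q\nabla M$ are bounded, and $e^\omega$ decays exponentially in $y$. Together with the $W^{2,1}_s$ bounds, this justifies the integrations by parts that follow.

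From $\mathcal Hq=f'(v)q$ and $q^2M_t=\operatorname{div}(q^2\nabla M)$, we obtain
$$I'=\int q^2\Theta\Big[\omega_t+2f'(v)-2|p|^2-2p\cdot\vartheta-\nabla\omega\cdot\zeta-Q\Big], \tag{11}$$
where
$$Q=\frac1G\sum_jD^2G(\partial_jM,\partial_jM)\ge\Big(1-\frac1m\Big)|\zeta|^2+\frac mC|\nabla M|^2 .$$
Here $C$ does not depend on $m$ or $n$.

We now eliminate $f'(v)$. Differentiating (1) in space gives
$$f'(v)\,qM=-\nabla q-\Delta(qM).$$
Take the scalar product with $2q\Theta\alpha$ and integrate. Since $M\cdot\alpha=1$,
$$2\int f'(v)q^2\Theta=\int q^2\operatorname{div}(\Theta\alpha)+2\int\nabla(qM):\nabla(q\Theta\alpha).$$
Using $M\cdot\partial_j\alpha+\alpha\cdot\partial_jM=0$, we can write the right side as
$$\int q^2\Theta\Big[\alpha\cdot\vartheta+2|p|^2+2p\cdot\vartheta+\mathcal R\Big],\qquad 
\mathcal R=\operatorname{div}\alpha+2\vartheta\cdot\nabla\log|M|+2\nabla M:\nabla\alpha .$$
Substituting in (11) removes both $f$ and $p$:
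$$I'=\int q^2\Theta\Big[-c^2+\alpha\cdot\nabla\omega+(\alpha-\nabla\omega)\cdot\zeta-Q+\mathcal R\Big]. \tag{12}$$

*Step 3: decay.* We have $|\mathcal R|\le C|\nabla M|(1+|\zeta|+|\nabla M|)$. By Young's inequality, the bracket in (12) is at most
$$-c^2+\alpha\cdot\nabla\omega+\tfrac14|\alpha-\nabla\omega|^2+o_m(1)=-c^2+\tfrac14|\alpha+\nabla\omega|^2+o_m(1),$$
where $o_m(1)\to0$ uniformly as $m\to\infty$.

On $\{G>0\}$ we have $|\alpha+\nu|^2\le(2c-r)^2-\eta/L^2$. Also $|\nabla\omega-\nu|\le r$. Hence $|\alpha+\nabla\omega|\le2c-\eta'$ for some $\eta'>0$. Fixing $m$ large, we get $I'\le-\sigma I$, with $\sigma>0$ independent of $n$.

By (10), $\omega(1,\cdot)\le o(R_n)$ on $U$, so $\omega(1,y)\le o(R_n)+Cd(y)$ everywhere. By (7) and the heat kernel bound for $v$, we have $q(1,y)\le Ce^{-d(y)^2/C}$. Thus the integrand of $I(1)$ is at most $e^{o(R_n)}$. For large $K$, its integral over $|y-x_n|\ge KR_n$ is bounded, because $r>|\nu|$.

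It follows that $I(1)\le e^{o(R_n)}$, and so $I(t_n)\to0$. If $\liminf q(t_n,x_n)>0$, the equicontinuity of $q$ and $\nabla v$ forces $\limsup\Phi(M(t_n,x_n))\le\eta$. Since $\eta$ and the admissible pair were arbitrary, the proposition follows. ∎

## 5. The tails

Put
$$h=1-c\,e\cdot M .$$
We have $h\ge0$ when $M\in\mathcal B$, with equality only if $M=e/c$. Our aim is to show that $h\equiv0$ for $w$. We use the notation $q,p,M,h$ for nonconstant limits of $v$ as well.

### Almost maxima

Let $F$ be upper semicontinuous with values in $[-\infty,\infty)$. Let $X_n=(t_n,x_n)$ be nearby. Suppose that $F(X_n)$ is bounded below and that $F\le o(R_n)$ on $\{t\ge1,\ |x-x_n|\le R_n/2\}$.

On that set, put $A_n=1+\sup F-F(X_n)$ and maximize
$$F(X)-\sqrt{A_n/R_n}\,\langle X-X_n\rangle.$$
The maximum points $X_n'$ are nearby and satisfy $F(X_n')\ge F(X_n)$. Moreover, $F\le F(X_n')+o(1)$ on bounded neighborhoods of $X_n'$. We call these points *almost maxima*.

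If $F$ is locally $W^{2,1}_s$ for all $s$ and $\mathcal HF$ is continuous where $F$ is finite, then at $X_n'$
$$\nabla F\to0,\qquad\liminf\mathcal HF\ge0. \tag{13}$$
To see this, make the maximum strict and mollify. If $F$ is $C^1$, then also $F_t\to0$.

The same penalization gives almost maxima of any upper semicontinuous $F\not\equiv-\infty$ that is bounded above on $\mathbb R^{1+N}$.

### Two maximum principles

Let $a$ be an endpoint of an interval $(a_{j-1},a_j)$ with $c_j=c$. By (2) and (T1), it is of one of three types.

- **A:** $f'(a)\le0$. Set $m_0=L$ and $\kappa_0=1/(2L^2)$.
- **B:** $a=0$ and $0<f'(0)<c^2/4$. Set $m_0=1/c$ and $\kappa_0=c^2/2$.
- **C:** $a=0$ and $f'(0)=c^2/4$. In this case we rescale so that $c=2$ and $f'(0)=1$.

In types A and B we have $\kappa_0\le c^2/2$, $m_0\ge1/c$ and $\kappa_0-\kappa_0^2m_0^2>f'(a)^+$.

In type C, put $\theta_0=1/(4(2+2L)^2)$ and $J=v/q$. For $\eta>0$ and a Lipschitz function $T$, define
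$$F_\eta=\log(h-\eta)+\theta_0\Big[\log q-2(t-\widetilde T)-\log(1+J)+|M|^2\Big]$$
on $\{h>\eta\}$, and $F_\eta=-\infty$ elsewhere.

**Lemma 6.** *The following statements hold for $v$ and for its nonconstant limits.*

(i) *In types A and B there is $\varepsilon>0$ such that no function $F=\log z-\kappa_0(t-\widetilde T)$ satisfies (13) along points where*
$$z>0,\qquad\mathcal Hz\le(f'(a)+\varepsilon)z,\qquad|\Delta\widetilde T|\le\varepsilon,\qquad|\nabla\widetilde T|\le m_0+o(1).$$

(ii) *In type C, for each $\eta_0>0$ there is $\varepsilon>0$ such that no $F_\eta$ with $\eta\ge\eta_0$ satisfies (13) along points where*
$$v\le\varepsilon,\qquad|\Delta\widetilde T|\le\varepsilon,\qquad\operatorname{dist}(\nabla\widetilde T,\mathcal B)\to0.$$

*Proof.* (i) We have
$$\mathcal HF=\mathcal Hz/z+|\nabla F-\kappa_0\nabla\widetilde T|^2-\kappa_0-\kappa_0\Delta\widetilde T.$$
For small $\varepsilon$, its upper limit along such points is negative.

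(ii) Let $\mathcal A=\mathcal H-2p\cdot\nabla$. Then $\mathcal A(z/q)=(\mathcal Hz-f'(v)z)/q$. In particular,
$$\mathcal AM=0,\qquad\mathcal Ah=0,\qquad\mathcal AJ=\big(f(v)/v-f'(v)\big)J.$$
With $K=-2\nabla\widetilde T$, we also have
$$\mathcal A\big[\log q-2(t-\widetilde T)\big]=-|p-K|^2+|K|^2-2+f'(v)-2\Delta\widetilde T.$$
Put $D^2=|p-K|^2+|\nabla J|^2/(1+J)^2+2|\nabla M|^2$. Combining these identities gives
$$\mathcal AF_\eta=|\nabla\log(h-\eta)|^2-\theta_0\big(D^2+1-|K|^2+o_\varepsilon(1)\big),$$
where $o_\varepsilon(1)\to0$ as $\varepsilon\to0$.

By (13),
$$|\nabla\log(h-\eta)|\le\theta_0(2+2L)D+o(1),\qquad\mathcal AF_\eta\ge-o(1)(1+D).$$
The choice of $\theta_0$ then yields
$$\tfrac12D^2+1-|K|^2\le o_\varepsilon(1)+o(1)(1+D),\qquad\text{with }|K|\le1+o(1).$$

Suppose the claim fails for arbitrarily small $\varepsilon$. A diagonal choice gives points where $h>\eta_0$ and
$$v\to0,\qquad D\to0,\qquad|K|\to1,\qquad\operatorname{dist}(-K/2,\mathcal B)\to0.$$
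By (9), $K\to-e$, and hence $p\to-e$.

Dividing (1) by $q$ gives $1=-p\cdot M-\operatorname{div}M+Jf(v)/v$. So $J=1-e\cdot M+o(1)$, and $J$ is bounded. Since $\nabla J=-M-Jp\to0$, we also have $M=Je+o(1)$. Therefore $J\to1/2$ and $M\to e/2$. This contradicts $h>\eta_0$. ∎

### Steepness

In Lemmas 7–9, $(a,b)=(a_{j-1},a_j)$ is any terrace interval with $c_j=c$. We write $T=T_{a+\delta}$, where $\delta>0$ is sufficiently small.

**Lemma 7.** *For every $m\in[0,1/c)$ there is $\kappa>0$ with $\kappa-\kappa^2m^2>f'(a)^+$ such that, along every nearby sequence,*
$$v(t_n,x_n)-a\le Ce^{\kappa(t_n-T(x_n))}. \tag{14}$$
*In types A and B one can take $\kappa=\kappa_0$. In type C, each $F_\eta$ is bounded above along every nearby sequence. In all types,*
$$\operatorname{dist}(\nabla T(x_n),\mathcal B)\to0. \tag{15}$$

*Proof.* The sequence $(T(x_n),x_n)$ is nearby by Lemma 2. In types B and C we have $f>0$ on $(0,\delta]$, so (15) follows from (6) and Proposition 5. It also holds for $\widetilde T$, since $\mathcal B$ is convex.

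*Types A and B.* Let $F=\log(v-a)^+-\kappa_0(t-\widetilde T)$. By (8), $F\le o(d(x))$. If $F\to\infty$ along a nearby sequence, the same holds along almost maxima. At these points $t<T$, so $a<v<a+\delta$. For small $\delta$, this contradicts Lemma 6(i). This proves (14).

By (14), limits along $(T(x_n),x_n)$ are nonconstant. So (6) and Proposition 5 give (15) in type A too.

*Type C.* By (6), $T-T_\lambda$ is bounded for each $\lambda\in(0,\delta)$. Hence $t-T\to-\infty$ implies $v\to0$.

By (7) and (8), $F_\eta\le o(d(x))$. Suppose $F_\eta\to\infty$ along a nearby sequence. The same then holds along almost maxima, where necessarily $t-T\to-\infty$. For a large mollification radius, this contradicts Lemma 6(ii). Changing the radius changes $F_\eta$ by a bounded amount. So $F_\eta$ is bounded above along nearby sequences.

Now choose $\kappa\in(1,2)$ with $\kappa-\kappa^2m^2>1$, and let $H=\log v-\kappa(t-\widetilde T)$. If (14) fails, (8) provides almost maxima $X_n$ of $H$ with $H(X_n)\to\infty$. At these points $t-T\to-\infty$ and $v\to0$.

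The almost-maximum property makes the functions $v(X_n+\cdot)/v(X_n)$ locally bounded. By (7) and parabolic estimates, they converge, with their first derivatives, to a nonnegative entire solution of $W_t=\Delta W+W$. It satisfies $W(0,0)=1$ and $W_t(0,0)=\kappa$.

By the representation of nonnegative ancient solutions of the heat equation [LZ],
$$W(t,x)=\int e^{\xi\cdot x+(1+|\xi|^2)t}\,d\mu(\xi)$$
for a probability measure $\mu$. The Cauchy–Schwarz inequality gives $|\nabla W(0,0)|^2\le\kappa-1$. Thus
$$J(X_n)\to1/\kappa,\qquad\limsup|M(X_n)|\le\sqrt{\kappa-1}/\kappa<1/2.$$
So $h(X_n)\ge2\eta$ for some $\eta>0$ and all large $n$. It follows that $F_\eta(X_n)\ge\theta_0H(X_n)-C\to\infty$, a contradiction. ∎

## 6. Identification of the limit

**Lemma 8.** *If $(x_n)$ is nearby, $\sigma_n\to\infty$ and $\sigma_n=o(R_n)$, then*
$$\frac{T(x_n+\sigma_ny)-T(x_n)}{\sigma_n}\to\frac{e\cdot y}c\qquad\text{locally uniformly in }y.$$

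*Proof.* By (15) and convexity, any subsequential limit is Lipschitz with gradient in $\mathcal B$. By (9), it suffices to show that its gradient $M_0$ at a point of differentiability satisfies $|M_0|\ge1/c$. Recentering at that point and shrinking the scale slowly, we may assume that the limit is $M_0\cdot y$.

Suppose $m:=|M_0|<1/c$, and take $\kappa$ from Lemma 7. Put $v_n(t,y)=v(T(x_n)-\sigma_n+t,x_n+y)$. For fixed $K,\varepsilon>0$ and large $n$, (14) gives
$$v_n(0,y)\le a+e^{-\kappa((1-\varepsilon)\sigma_n+M_0\cdot y)}\qquad\text{for }|y|\le K\sigma_n.$$
Changing the datum outside this ball changes the solution at $(\sigma_n,0)$ by at most $Ce^{(\|f'\|_\infty-K^2/8)\sigma_n}$. This tends to $0$ if $K$ is large.

If $m>0$, put $\mu=\kappa m$. Choose $\gamma\in(c,1/m)$ with $\gamma\mu-\mu^2>f'(a)^+$, and then $\varepsilon$ with $\gamma m<1-\varepsilon$. With $g$ from Lemma 1(c), compare $v_n$ with
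$$g\Big(\frac{M_0\cdot y+(1-\varepsilon)\sigma_n}{m}-\gamma t-C\Big).$$
This gives $\limsup v_n(\sigma_n,0)\le a$.

If $m=0$, choose $\varepsilon$ with $\kappa(1-\varepsilon)>f'(a)^+$. Comparison with the ODE $z'=f(z)$ gives the same conclusion.

Both cases contradict $v_n(\sigma_n,0)=a+\delta$. ∎

A diagonal argument now shows that every locally uniform limit $T^\infty$ of $T(x_n+\cdot)-T(x_n)$, with $(x_n)$ nearby, satisfies
$$T^\infty(y)-T^\infty(y-se)=s/c+o(s)\qquad\text{as }s\to\infty,\text{ uniformly in }y. \tag{16}$$

**Lemma 9.** *For each $\lambda\in(a,b)$, the difference $T_\lambda-T$ is bounded along every nearby sequence.*

*Proof.* The lower bound follows from (14). For the upper bound, it suffices to treat $\lambda=\beta$ close to $b$. By Lemma 1(b), we may assume that $\psi_{\beta,\gamma'}$ descends to $a+\delta$ for some $\gamma'>c$.

By Lemma 2, $T_\beta-T=o(d(x))$. If this difference is unbounded along a nearby sequence, take almost maxima $x_n$ at which it tends to infinity. Let $\hat w$ be a limit of $v$ along $(T_\beta(x_n),x_n)$.

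Since $T$ is Lipschitz, $\hat w\ge a+\delta$ everywhere. Since $f(\beta)>0$, we have $\hat w_t>0$. The function $S(y)=\lim\,[T_\beta(x_n+y)-T_\beta(x_n)]$ is the arrival time of the level $\beta$ for $\hat w$. The almost-maximum property and (16) give
$$S(-se)\le T^\infty(-se)=-s/c+o(s).$$

Fix $\gamma\in(c,\gamma')$. Build (4) from $\psi_{\beta,\gamma'}$, now extended by $a+\delta$ on the right. It is a subsolution wherever it exceeds $a+\delta$. Centered at $-se$, its initial value lies below $\hat w$ at time $S(-se)+C$, by (5). Since $\hat w\ge a+\delta$, comparison applies and gives
$$0=S(0)\le S(-se)+C+s/\gamma.$$
This is impossible for large $s$. ∎

### Proof of the Theorem

Call an interval $(a_{j-1},a_j)$ *active* if $w$ takes a value in it. At least one interval is active, and every active interval has $c_j=c$ by Lemma 2.

By Lemma 9, $w$ takes every value $\lambda$ of an active interval at every spatial point. So $w_t>0$ by (6), and $M\in\mathcal B$ everywhere by Proposition 5. The arrival times $T^w_\lambda$ of these values satisfy (16). Within one active interval they differ by bounded functions.

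Let $h^*=\sup h\ge0$, computed for $w$. Suppose that $h^*>0$.

*Step 1: the supremum is approached away from the floors.* For small $\delta>0$, let $\mathcal K$ be the set of points where $w$ is at distance at least $\delta$ from every floor. We claim that $\sup_{\mathcal K}h=h^*$.

If not, choose $\eta$ with $\max(h^*/2,\sup_{\mathcal K}h)<\eta<h^*$. For some floor $a$, the open set
$$\mathcal D=\{h>\eta,\ |w-a|<\delta\}$$
is nonempty. The function
$$z=(h-\eta)w_t=(1-\eta)w_t+c\,\partial_ew$$
solves $\mathcal Hz=f'(w)z$. It is positive in $\mathcal D$ and vanishes on $\partial\mathcal D$. In the three cases below, the test function is set equal to $-\infty$ outside $\mathcal D$.

- *The solution $w$ takes a value below $a$.* Then the interval below $a$ is active, and $a$ is of type A. On $\mathcal D$ we have $t>T^w_{a-\delta}$. Hence $\log z-\kappa_0(t-\widetilde T^w_{a-\delta})$ is bounded above. Its almost maxima contradict Lemma 6(i).

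- *We have $w>a$ everywhere, and $a$ is of type A or B.* Then the interval above $a$ is active. By (7) and (14), $w_t\le Ce^{\kappa_0(t-T^w_{a+\delta})}$. Hence $\log z-\kappa_0(t-\widetilde T^w_{a+\delta})$ is bounded above. Its almost maxima contradict Lemma 6(i).

- *We have $w>a=0$ everywhere, and $a$ is of type C.* By Lemma 7, the function $F_\eta$ formed from $w$ and $T^w_\delta$ is bounded above. Its almost maxima in $\mathcal D$ contradict Lemma 6(ii), with $\eta_0=h^*/2$.

In each case the required smallness of $\delta$ does not depend on $\eta$. This proves the claim.

*Step 2: the strong maximum principle.* Translate $w$ along points of $\mathcal K$ where $h\to h^*$, and let $\hat w$ be a limit. Then $\lambda=\hat w(0,0)$ lies in an active interval. The function
$$(h^*-1)\hat w_t-c\,\partial_e\hat w$$
is a bounded nonnegative solution of the linearized equation, and it vanishes at the origin. By the strong maximum principle and forward uniqueness, it vanishes identically. Therefore
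$$\hat w\big(-(1-h^*)s/c,\,-se\big)=\lambda\qquad\text{for all }s. \tag{17}$$

Take $\lambda'>\lambda$ in the same interval. By the uniformity in (16) and Lemma 9, $\hat w$ reaches $\lambda'$ at the point $-se$ at time $-s/c+o(s)$. For large $s$ this is earlier than $-(1-h^*)s/c$, which contradicts (17).

*Step 3: conclusion.* We have shown that $h\equiv0$, so $M\equiv e/c$. Thus $w$ is a decreasing traveling wave with direction $e$ and speed $c$. Its supremum is the upper endpoint $a_j$ of the highest active interval, and $c_j=c$. By the uniqueness noted after (3), $w$ is a translate of $\varphi_j(x\cdot e-c_jt)$. Lemmas 3 and 4 transfer the conclusion to $u$. ∎

## 7. Proofs of the corollaries

If $t_n\to\infty$ and $d(x_n)$ is bounded, then $u(t_n,x_n+\cdot)\to1$ by (I) and (D). If $t_n\ge1$ is bounded and $d(x_n)\to\infty$, the limit is $0$ by the heat kernel bound.

**Corollary A.** Suppose $R_n=d(x_n)\to\infty$. Choose $\xi_n\in\pi(x_n)$ and assume that $(x_n-\xi_n)/R_n\to e$. By (O), for $y_n\in U$,
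$$|x_n-y_n|^2\ge R_n^2+|y_n-\xi_n|^2-o(1)R_n|y_n-\xi_n|.$$
Hence $|x_n-y_n|/R_n\to1$ forces $|y_n-\xi_n|=o(R_n)$. So $(x_n)$ has direction $e$, and the Theorem gives the inclusion "$\subset$".

Conversely, let $e\in\mathcal E$, with a corresponding sequence $(x_n)$. For large $n$, choose $t_n\ge1$ with $u(t_n,x_n)=\varphi_i(s)$. Then $t_n\to\infty$, and the Theorem gives $u(t_n,x_n+x)\to\varphi_i(x\cdot e+s)$. The floors are obtained by letting $s\to\pm\infty$, since $\Omega(u)$ is closed. ∎

**Corollary B.** Let $R_n=d(x_n)\to\infty$. Along a subsequence, $d(x_n+R_ny)/R_n$ converges locally uniformly to a $1$-Lipschitz function $D(y)$.

Let $y\in B_{1/2}$ be a point of differentiability of $D$, and put $z_n=x_n+R_ny$. Suppose that $y_n\in U$, $|z_n-y_n|/d(z_n)\to1$ and $(z_n-y_n)/|z_n-y_n|\to e'$. Then $D(y-se')=D(y)-s$ for small $s>0$, so $e'=\nabla D(y)$.

Thus $(z_n)$ has a direction, and by the Theorem $z_n$ is $\varepsilon$-planar for large $n$. Rademacher's theorem and dominated convergence finish the proof. ∎

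**Corollary C.** Bounded local oscillation gives (D). Let $t_n\to\infty$ and let $x_n'$ be bounded. If $x_{n,N}$ is bounded above, the limit is $1$.

Suppose $x_{n,N}\to\infty$. For every $\varepsilon>0$, the support lies in $\{y_N\le\varepsilon|y'|+C_\varepsilon\}$. Also $d(x_n)\le x_{n,N}+C$. Hence $(x_n)$ has direction $e_N$, and the Theorem gives $\nabla_{x'}u(t_n,x_n)\to0$.

If moreover $u(t_n,x_n)=\lambda$ is not a floor, the limit is a front. Then $\partial_Nu(t_n,x_n)$ stays away from $0$, so the slope of the level set tends to $0$. ∎
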